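# Compact Brownian surfaces of large genus: limit laws for distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take the Brownian surface of genus $g$ and unit area, and multiply its metric by $(80g)^{1/4}$. We show that, as $g\to\infty$, the distances between independent uniform points, the eccentricities of these points and the diameter converge jointly in distribution, once centered by one, two and three times $\log(120g)$ respectively. The limit is an explicit function of independent Gumbel variables and of a Poisson process, of the kind known for the complete graph with exponential edge lengths. We also prove that the area of a ball follows a deterministic logistic curve, simultaneously for all centers. The proofs rest on a law of large numbers for the cut locus of finitely many points, which we obtain by comparison with an explicit random walk.

## 1. Introduction

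### 1.1 Context

**Brownian surfaces.** Take a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces. Multiply its graph metric by $(9/(8n))^{1/4}$ and give mass $1/n$ to each vertex. For fixed $g$, the result converges in distribution, in the Gromov–Hausdorff–Prokhorov sense, to the *Brownian surface* $(\mathsf S_g,d,\mu)$. This is due to Le Gall [LG13] and Miermont [Mie13] for $g=0$, and to Bettinelli and Miermont [BM22] in general.

The small-scale geometry of $\mathsf S_g$ does not depend on $g$, but its global geometry does, and is far less understood. Chapuy [Cha10] expressed the distance profile in terms of a biased Brownian snake, and Guitter [Gui10] computed the two-point function of the torus. This paper describes the metric of $\mathsf S_g$ as $g\to\infty$.

**Random surfaces of large genus.** Mirzakhani [Mir13] showed that Weil–Petersson random surfaces have diameter of order $\log g$. For triangulations whose genus is proportional to their size, Budzinski and Louf [BL21] identified the local limit. Budzinski, Chapuy and Louf [BCL23] proved that distances are logarithmic and that two typical distances differ by a tight amount. They conjectured that the typical distance and the diameter, divided by the logarithm of the size, converge to constants in the ratio $1:3$. Lions [Lio26] recently proved the convergence of the typical distance. As far as we know, no limit law has been obtained for distances in these models or in $\mathsf S_g$.

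**Mean-field distances.** Give the edges of the complete graph on $N$ vertices independent exponential lengths of mean $N$. Janson [Jan99] proved that the typical distance, the eccentricity of a typical vertex and the diameter are asymptotic to one, two and three times $\log N$, and found limit laws for the first two. See [AB10] for the joint law of typical distances. Bhamidi and van der Hofstad [BH17] obtained the limit law of the diameter, which had appeared in the work of Riordan and Wormald [RW10] on barely supercritical random graphs.

These proofs rely on the independence of the edges. Fixing the genus of a surface is a global constraint that leaves no such independence. We show that $\mathsf S_g$ nevertheless has limit laws of the same form, with $N=120g$.

### 1.2 The main convergence result

Throughout, we set
$$\lambda_g=(80g)^{1/4},\qquad L=\log(120g),\qquad F(y)=\frac1{1+e^{-y}} .$$
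The eccentricity of a point is $\operatorname{ecc}(x)=\max_y d(x,y)$. A *Gumbel variable* is minus the logarithm of a standard exponential variable. Let $Y_1>Y_2>\cdots$ be the atoms of a Poisson process with intensity $e^{-y}dy$ on $\mathbb R$. Let $G_i$, $G_{ij}$, $G'_{ia}$, $G''_{ab}$ be Gumbel variables, independent of each other and of this process.

**Theorem 1.1.** *Let $x_1,x_2,\dots$ be independent $\mu$-distributed points of $\mathsf S_g$. As $g\to\infty$, the following convergences hold jointly in distribution, for finitely many indices $i<j$:*
$$
\begin{aligned}
\lambda_g\,d(x_i,x_j)-L&\longrightarrow G_i+G_j-G_{ij},\\
\lambda_g\operatorname{ecc}(x_i)-2L&\longrightarrow G_i+\max_a\,(Y_a-G'_{ia}),\\
\lambda_g\operatorname{diam}(\mathsf S_g)-3L&\longrightarrow \max_{a<b}\,(Y_a+Y_b-G''_{ab}).
\end{aligned}
$$

The maxima are finite, since $-G$ has a doubly exponential upper tail. The variable $G_i$ measures the delay before balls around $x_i$ start growing at full speed. The atoms $Y_a$ measure the lengths of the longest tentacles of the surface.

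Let $m(x)$ be the median distance from $x$, that is, the least $r$ such that the ball $B(x,r)$ contains half of the area. The function $m$ is $1$-Lipschitz. Up to the shift $m(x)$, all balls grow in the same deterministic way.

**Theorem 1.2.** *As $g\to\infty$, in probability,*
$$\sup_{x\in\mathsf S_g}\ \sup_{r\ge0}\ \Big|\mu\big(B(x,r)\big)-F\big(\lambda_g(r-m(x))\big)\Big|\longrightarrow0 .$$

**Method of proof.** Miermont's bijection [Mie09] encodes a surface with $k$ marked points by a labeled cubic map with $k$ faces, which is the cut locus of these points. We scan the vertices of this map by increasing label. Up to a polynomial factor, the law of what we see is dominated by that of an explicit random walk. This yields a law of large numbers for the labels and shows that the faces are perfectly mixed (Proposition 3.1).

The limiting profile is built from the solution $\operatorname{sech}^2(y/2)$ of $\Phi''=\Phi-\frac32\Phi^2$. This is the saddle point that governs large orders of perturbation theory for the cubic oscillator, in the approach of Bender and Wu [BW73] and Lipatov [Lip77]. We use none of their results.

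Distances between the marked points are then functions of minima of many independent labels, which gives the Gumbel variables. Extremal points are not typical, so the bijection does not apply to them directly. We show that each of them lies beyond a narrow neck, and that cutting at the neck produces a typical point.

### 1.3 Perspectives

By [BM22] and a diagonal argument, Theorem 1.1 holds for quadrangulations whose genus tends to infinity slowly enough with their size. We expect it for all $1\ll g\ll n$, and we expect a version with rounding effects when $g$ is proportional to $n$. We do not prove this here. In these regimes the cut locus need not be cubic, and Section 3 would need a substitute.

### 1.4 Organization of the paper

Section 2 presents the encoding. Section 3 proves the law of large numbers and Theorem 1.2. Section 4 treats typical points. Section 5 treats extremal points and completes the proof of Theorem 1.1.

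The number $k$ of marked points is fixed, and $g\to\infty$. The constants $K,c>0$ may change from line to line. A quantity is *negligible* if it is $O(g^{-p})$ for every $p$. An event holds *with overwhelming probability* (w.o.p.) if the probability of its complement is negligible.

## 2. Labeled maps and Brownian surfaces

### 2.1 Brownian trees

Let $\mathbb N_x$ be the excursion measure of the Brownian snake started from $x$, normalized so that the height exceeds $h$ with measure $1/(2h)$. We regard it as a measure on real trees carrying a contour order, an area measure of total mass $\sigma$, and labels $\ell$ equal to $x$ at the root. We set
$$\mathbf n_x=e^{-\sigma/32}\,\mathbb N_x .$$
The constant $1/32$ fixes the unit of length. A *forest* along a path $(w_t)$ is a Poisson collection of trees, grafted with intensity $2\,dt\,\mathbf n_{w_t}$. We use two classical facts [LG99, Del03].

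**Exit measures.** We have $\mathbb N_x(1-e^{-\sigma/32})=1/8$. If $I$ is an open interval, then $f(x)=\mathbf n_x(\text{some label lies outside }I)$ solves $f''=f+4f^2$ in $I$. Moreover,
$$\mathbf n_x(\max\ell\ge x+h)=\mathbf n_x(\min\ell\le x-h)=u(h):=\frac{3}{8\sinh^2(h/2)} .\tag{2.1}$$
Note that $u(h)=\frac32e^{-h}(1+O(e^{-h}))$ for $h\ge1$.

**Spinal decomposition.** Under $\mathbf n_x$, mark one of the subtrees above height $t$, according to the counting measure. The labels along the ancestral line then form a Brownian motion $B$ on $[0,t]$, weighted by $e^{-t/2}$. Each side of this line carries an independent forest along $B$, and the marked subtree is distributed according to $\mathbf n_{B_t}$.

Integrating over $t$ amounts to marking a point according to the length measure of the tree. Integrating over $t$ and omitting the marked subtree gives $\mathbf n_x$ with a point marked according to the area measure. In particular, the mean area with label in $dy$ is $e^{-|x-y|}dy$.

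**Lemma 2.1.** *For $h,h'\ge1$, we have $\mathbf n_0(\max\ell\ge h,\ \min\ell\le-h')\le Ke^{-h-h'}$.*

*Proof.* Let $f_+$, $f_-$ and $f$ be the exit functions of $(-\infty,h)$, $(-h',\infty)$ and $(-h',h)$. We must bound $w=f_++f_--f$, which satisfies
$$w-w''=4(f^2-f_+^2-f_-^2)\le 8f_+f_- .$$
On $[1-h',h-1]$, the right side is at most $Ke^{-h-h'}$. At both endpoints, $w\le\min(f_+,f_-)\le Ke^{-h-h'}$. The maximum principle concludes. ∎

### 2.2 Labeled maps

A *limb* from $x$ to $x'$ is a path with two independent forests, one on each side. The path is a Brownian bridge from $x$ to $x'$ whose duration $t$ is weighted by $e^{-t/2}p_t(x'-x)\,dt$, where $p_t$ is the Gaussian density. This measure has mass $e^{-|x-x'|}$.

Normalize it, and let $J$ be the interval with endpoints $x,x'$. The Markov property gives
$$\text{mean occupation density of the path at }y\;=\;\mathbb P(\text{the path hits }y)\;=\;e^{-2\operatorname{dist}(y,J)} .\tag{2.2}$$
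Replacing $1/32$ by $1/64$ and using scaling, we also get
$$\mathbb E\big[\exp(\text{area of the limb}/64)\big]\le 2e^{|x-x'|} .\tag{2.3}$$

A *scheme* is a cubic map of genus $g\ge1$ with $k$ numbered faces. It has $V=4g-4+2k$ vertices. To build a *labeled map*, choose a scheme with weight $1/\operatorname{Aut}$, label its vertices according to Lebesgue measure modulo translation, and put a limb on each edge. Let $Z_{g,k}$ be the total mass of the resulting measure, and let $\mathbb P_{g,k}$ be its normalization.

The union of the paths is the *core*. We write $\ell_e^-\le\ell_e^+$ for the labels of the endpoints of an edge $e$. Rank the vertices so that $\ell_1<\dots<\ell_V$, and fix the translation by $\ell_{V/2}=0$. Let $C_r\ge1$ be the number of edges joining the first $r$ vertices to the others. Since
$$\sum_e(\ell_e^+-\ell_e^-)=\sum_{r<V}C_r(\ell_{r+1}-\ell_r),$$
a ranked scheme has weight $\prod_{r<V}C_r^{-1}$. Given the ranked scheme, the variables $\xi_r=C_r(\ell_{r+1}-\ell_r)$ are independent standard exponentials.

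**Lemma 2.2.** *We have $Z_{g,k}\ge g^{-K}\big(10V/(3e)\big)^{V/2}$.*

*Proof.* Let $t_g$ be the constant such that there are asymptotically $t_gn^{5(g-1)/2}12^n$ rooted maps of genus $g$ with $n$ edges. The formula of Chapuy, Marcus and Schaeffer [CMS09] for $t_g$ as a sum over ranked schemes reads
$$Z_{g,1}=2^{11g-8}\,3^{-g}\,\Gamma\big(\tfrac{5g-3}2\big)\,t_g .$$
The numbers $\tau_g=2^{5g-2}\Gamma(\frac{5g-1}2)t_g$ satisfy $\tau_1=1/3$ and
$$\tau_{g+1}=\frac{25g^2-1}3\,\tau_g+\frac12\sum_{h=1}^g\tau_h\tau_{g+1-h};$$
see [BM22, Section 1.5]. Hence $\tau_g\ge c\,(25/3)^g((g-1)!)^2$, and
$$Z_{g,1}=\frac{2^{6g-5}\,\tau_g}{3^g(5g-3)}\ge g^{-K}(20/3)^{2g}(2g)! .$$

To add a face, subdivide an edge and attach to the new vertex a pendant edge ending in a loop. This operation can be undone, and integrating over the two new labels does not decrease the weight. Thus $Z_{g,k}\ge cZ_{g,k-1}$, and Stirling's formula gives the claim. ∎

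### 2.3 Encoding pointed surfaces

Let $\Gamma$ be a Gamma variable with parameter $\frac52(g-1)+k$. Let $\mathsf S$ be an independent copy of $\mathsf S_g$, with distances multiplied by $(32\Gamma)^{1/4}$ and areas by $32\Gamma$. We write $\mathbb P^{(k)}$ for the law of $\mathsf S$ with $k$ independent uniform points $s_1,\dots,s_k$.

From now on, $d$, $\mu$ and $m$ refer to $\mathsf S$. Its area is $80g(1+O(g^{-1/3}))$ w.o.p. It therefore suffices to prove both theorems for $\mathsf S$, with $\lambda_g$ replaced by $1$ and $\mu$ normalized. Changing $k$ multiplies the law of $\mathsf S$ by a density that is $1+o(1)$ w.o.p., and we will do so without comment.

Add *delays* $\delta\in\mathbb R^k$, taken modulo translation, according to the measure
$$\mathbf M_k=\mathbb P^{(k)}(d\mathsf S,ds)\ \mathbf 1\big\{|\delta_i-\delta_j|<d(s_i,s_j)\text{ for all }i\ne j\big\}\,d\delta .$$
Set $d_i=d(s_i,\cdot)+\delta_i$. In a labeled map, let $A_i(y)$ be the area of the points of face $i$ with label at most $y$. For $i\ne j$, let $\beta_{ij}$ be the least label on the paths of the core that separate faces $i$ and $j$.

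**Proposition 2.3.** *The normalization of $\mathbf M_k$ can be coupled with $\mathbb P_{g,k}$ so that the following hold.*

1. *The delay $\delta_i$ is the least label in face $i$.*
2. *For all $y$, we have $\mu\{\min_id_i\le y\}=\sum_iA_i(y)$ and $\mu\{d_i\le y\}\ge A_i(y)$.*
3. *For $i\ne j$, we have $2\min_{i'\ne j'}\beta_{i'j'}\le d(s_i,s_j)+\delta_i+\delta_j\le2\beta_{ij}$.*

*Proof.* Miermont's bijection [Mie09, Theorem 4] takes a bipartite quadrangulation with $k$ marked vertices and integer delays such that $|\delta_i-\delta_j|<d(s_i,s_j)$ and $\delta_i-\delta_j\equiv d(s_i,s_j)$ modulo $2$. It returns a map of the same genus with $k$ faces, drawn on the unmarked vertices and labeled by $\min_id_i$.

The vertex $s_i$ lies in face $i$, the labels around this face are given by $d_i$, and their minimum is $\delta_i+1$. Each edge of the quadrangulation lies in one face and corresponds to one of its corners. This gives discrete versions of the first two properties, and of the upper bound in the third.

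For the lower bound, follow a geodesic from $s_i$ to $s_j$. Let $z$ be the vertex where it first leaves face $i$, and let $z'$ be the vertex where it last enters face $j$. Both lie on edges separating two faces, and $d(s_i,s_j)+\delta_i+\delta_j\ge\ell(z)+\ell(z')$.

Now fix $g$ and give weight $12^{-n}e^{-an/32}$ to objects with $n$ quadrangles. Multiply areas by $a$ and distances by $(9a/8)^{1/4}$, and let $a\to0$. The law of the labeled map converges to $\mathbb P_{g,k}$ by [Mie09]. The pointed quadrangulations converge by [BM22, Theorem 1.5], and the edge and vertex measures have the same limit.

The admissible delays are the points of a translate of $(2\mathbb Z)^{k-1}$ lying in the polytope that defines $\mathbf M_k$. Areas and diameters are tight, because the labeled map controls them. Any subsequential limit of the joint law is thus a suitable coupling. ∎

For $k=1$, the metric is explicit. The contour of the face is a circle. For two times $t,t'$ on it, set
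$$d^\circ(t,t')=\ell(t)+\ell(t')-2\max_I\min_I\ell,$$
where $I$ ranges over the two arcs joining $t$ and $t'$. By [BM22, Proposition 6.1], $d$ is the largest pseudometric below $d^\circ$ that vanishes on pairs of times coding the same point of the labeled map. The measure $\mu$ is the image of Lebesgue measure, and $\ell=d(s_1,\cdot)+\delta_1$.

**Lemma 2.4.** *For every $p$, there is $K$ such that $\mathbb E[\operatorname{diam}(\mathsf S)^p]\le g^K$, and such that, with probability $1-O(g^{-p})$, all balls of radius $1/g$ have area at least $g^{-K}$.*

*Proof.* Take $k=1$. The range $\ell_V-\ell_1$ is at most $\sum_r\xi_r$. By (2.1) and (2.2), a limb contains a label at distance more than $h$ from $[\ell_e^-,\ell_e^+]$ with probability at most $Ke^{-h}$. The diameter is at most twice the range of all labels, which gives the first claim.

The duration of a limb is less than $h$ with probability at most $K\sqrt h$. So, with probability $1-O(g^{-p})$, all durations lie in $[g^{-K},g^K]$ and all label increments are at most $g^K$.

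Given these data, each forest is coded by a Brownian motion with drift $-1/4$, stopped at a hitting time. Its labels are the sum of a Brownian snake and a Brownian bridge. By Kolmogorov's criterion, the $1/5$-Hölder norm of $\ell$ along the contour is at most $g^K$ with probability $1-O(g^{-p})$. Since $d\le d^\circ$, the second claim follows. ∎

We record two consequences. First, an event that is negligible under $\mathbb P_{g,k}$ or $\mathbb P^{(k)}$ is negligible under $\mathbf M_k$, since the volume of the delay polytope has polynomial moments. Second, suppose that a property of one or two uniform points holds w.o.p. Then, w.o.p., every point or pair is within distance $1/g$ of a point or pair having this property.

## 3. The scheme in large genus

### 3.1 A law of large numbers

Set
$$\varphi(y)=\frac{15V}{32}\operatorname{sech}^6(y/2),$$
so that $\int\varphi=V$. For $0<r<V$, define $y_r$ by $\int_{-\infty}^{y_r}\varphi=r$, and set $\varphi_r=\varphi(y_r)$ and $\bar r=\min(r,V-r)$. As functions of $r$, the quantities $y_r$ and $\varphi_r$ have derivatives $1/\varphi_r$ and $-3\tanh(y_r/2)$. Moreover,
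$$\varphi_r\asymp\bar r,\qquad e^{3|y_r|}\asymp V/\bar r .\tag{3.1}$$

A vertex is *extreme* if its rank satisfies $\bar r<V^{1/8}$. We let $\pi_i$ be the proportion of the corners of the scheme that lie in face $i$.

**Proposition 3.1.** *Under $\mathbb P_{g,k}$, the following hold w.o.p., with a deterministic $o(g)$.*

1. *We have $|C_r-\varphi_r|\le\bar r^{2/3}$ if $\bar r\ge V^{1/8}$, and $C_r\ge3\bar r-2\log\log g$ otherwise.*
2. *For all $i,j,r$, the number of edges that have faces $i$ and $j$ on their two sides, and whose lower endpoint has rank at most $r$, is*
$$(2-\mathbf 1_{i=j})\,\pi_i\pi_j\int_{-\infty}^{y_r}\frac{3\varphi(y)}{1+e^{y}}\,dy+o(g).$$
*The same holds for upper endpoints, with $e^{-y}$ in place of $e^y$.*

A ranked scheme with these properties is called *regular*.

*Proof.* **Step 1: domination.** Choose uniformly a first half-edge at each vertex. This orders the $3V$ half-edges. The ranked scheme becomes a perfect matching of them, with weight $3^{-V}\prod_{r<V}C_r^{-1}$.

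Give a half-edge the sign $+$ if it precedes its partner, and $-$ otherwise. The *record* of the scheme lists, for each vertex, its three signs $\varepsilon_1,\varepsilon_2,\varepsilon_3$ and the numbers $i_1,i_2,i_3$ of the faces containing its corners.

The $p$-th half-edge of a vertex lies between corners $p$ and $p+1$, with indices modulo $3$. Its *type* is $(i_p,i_{p+1})$ if $\varepsilon_p=+$, and $(i_{p+1},i_p)$ otherwise. The two halves of an edge thus have the same type. Let $C_r^{ij}$ be the sum of the signs of the half-edges of type $(i,j)$ at the first $r$ vertices.

Scan the half-edges in order. Each negative one must be matched with a still unmatched positive one of the same type. For each type, the number of unmatched half-edges performs a Dyck path. The product of the heights at which its down steps start equals the product, over all its steps, of the square root of the higher endpoint. So the number of matchings with a given record is at most
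$$\prod_{r=1}^V\Big[(C_{r-1}+3k^2)^{3/2}\prod_{p=1}^3R_r^{\varepsilon_p}(i_p,i_{p+1})\Big],\qquad R_r(i,j)=\Big(\frac{C^{ij}_{r-1}+3}{C_{r-1}+3k^2}\Big)^{1/2}.$$
Here $R^+=R$ and $R^-=R^{\mathsf T}$, and the signs and faces in the $r$-th factor are those of vertex $r$. The matrix $R_r$ has Frobenius norm $1$, so
$$\omega_r:=\operatorname{Tr}\big(R_r^{\varepsilon_1}R_r^{\varepsilon_2}R_r^{\varepsilon_3}\big)\le1 .$$

Define $\theta_{V/2}=0$ and $\theta_{r+1}=\theta_r-1/(2\varphi_r)$. Since $y_{r+1}-y_r=1/\varphi_r+O(\bar r^{-2})$, we have
$$\theta_r=-y_r/2+O(1/\bar r).\tag{3.2}$$

Let $\mathbb Q$ be the law of the following random record. All signs are independent, and a sign at vertex $r$ equals $\varepsilon$ with probability $e^{\varepsilon\theta_r}/(2\cosh\theta_r)$. Given the past and the signs at vertex $r$, its faces are chosen with probability $\omega_r^{-1}\prod_pR_r^{\varepsilon_p}(i_p,i_{p+1})$. We stop choosing faces if some $C_r^{ij}$ becomes negative, which does not happen for the record of a scheme.

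For $C\ge1$, concavity of the logarithm gives
$$\frac{(C+3k^2)^{3/2}}C\le(C+K)^{1/2}\le\Big(\frac{\varphi_r}e\Big)^{1/2}\exp\frac{C+K}{2\varphi_r}.$$
Since $C_0=C_V=0$, summation by parts gives
$$\sum_{r<V}\frac{C_r}{2\varphi_r}=\sum_{r\le V}\theta_r(C_r-C_{r-1}).$$
The total weight of the schemes with a given record is therefore at most
$$K\Big(\frac83\Big)^V\ \prod_{r\le V}\cosh^3\theta_r\ \prod_{r<V}\Big(\frac{\varphi_r}e\Big)^{1/2}e^{K/\varphi_r}\ \times\ \mathbb Q(\text{record})\prod_r\omega_r .$$

By (3.2), we have $\varphi_r^{1/2}\cosh^3\theta_r=\varphi(0)^{1/2}e^{O(1/\bar r)}$. The factor before the sign $\times$ is thus at most
$$g^K(8/3)^V\big(\varphi(0)/e\big)^{V/2}=g^K\big(10V/(3e)\big)^{V/2}.$$
This matches the lower bound of Lemma 2.2, and we obtain
$$\mathbb P_{g,k}(\text{record})\le g^K\,\mathbb Q(\text{record})\prod_r\omega_r .\tag{3.3}$$
In particular, events that are negligible under $\mathbb Q$ are negligible under $\mathbb P_{g,k}$. Moreover, $\sum_r(1-\omega_r)\le\log^2g$ w.o.p. under $\mathbb P_{g,k}$.

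**Step 2: the signs.** Under $\mathbb Q$, the sum of the signs at the first $r\le V/2$ vertices has mean
$$\sum_{r'\le r}3\tanh\theta_{r'}=\varphi_r+O(\log g).$$
Hoeffding's inequality gives the first bound when $r\ge V^{1/8}$.

At a vertex of rank $r<V^{1/8}$, a sign is negative with probability at most $Ke^{y_r}\le KV^{-7/24}$. The expected number of negative signs at these vertices is $O(V^{-1/6})$, so there are at most $\log\log g$ of them w.o.p. This proves the first property for $r\le V/2$. For $r>V/2$, use $C_V=0$ and read the signs from the other end.

**Step 3: the faces.** Let $R$ be a nonnegative matrix of Frobenius norm $1$. The equality $\operatorname{Tr}(R^{\varepsilon_1}R^{\varepsilon_2}R^{\varepsilon_3})=1$ forces the operator norm of $R$ to be $1$. Then $R=vw^{\mathsf T}$ for nonnegative unit vectors $v,w$. The trace equals $\langle v,w\rangle$ or $\langle v,w\rangle^3$, so $v=w$.

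When $R_r=vv^{\mathsf T}$, the three faces are independent under $\mathbb Q$, with law $(v_i^2)$. Each type then has law $(R_r(i,j)^2)$, which is a product law. By compactness, these statements remain approximately true when $\omega_r$ is close to $1$.

Fix $\eta>0$, and consider the ranks with $\bar r\ge\eta V$. There $C_r\ge c\eta V$, by Step 2. Let $P_r=(C_r^{ij}/C_r)_{i,j}$. For all but $o(V)$ of these ranks, $\omega_r=1-o(1)$. At such ranks, $P_{r-1}$ is within $o(1)$ of a matrix $(p_ip_j)$, and also within $o(1)$ of the conditional law of each type at vertex $r$.

Writing $\mathbf e_p$ for the indicator matrix of the type of the $p$-th half-edge, we have
$$P_r-P_{r-1}=\frac1{C_r}\sum_{p=1}^3\varepsilon_p\,(\mathbf e_p-P_{r-1}).$$
Condition on all the signs. The conditional means of these increments have total size $o(1)$. By Azuma's inequality under $\mathbb Q$, their martingale part is $O(V^{-1/3})$ w.o.p. Hence there is a single probability vector $p$ such that $P_r=(p_ip_j)+o(1)$ throughout the range.

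A second application of Azuma's inequality counts the positive half-edges of type $(i,j)$ up to rank $r$. Their number is
$$p_ip_j\sum_{r'\le r}\frac3{1+e^{y_{r'}}}+o(V)+O(\eta V).$$
The same holds for negative half-edges, with $e^{-y_{r'}}$. Counting all half-edges gives $p=\pi+o(1)+O(\eta)$. Since $\eta$ is arbitrary, the second property follows. ∎

### 3.2 Labels and areas

All estimates in this subsection are conditional on a regular ranked scheme, and uniform over such schemes.

**Lemma 3.2.** *W.o.p., we have $\ell_r=y_r+o(1)$ for all non-extreme vertices, $\ell_V-\ell_1\le\log^2g$, and all limbs have area at most $\log^3g$. With probability $1-o(1)$, we have $|\ell_r|\le0.4L$ for all $r$.*

*Proof.* Recall that $\ell_{r+1}-\ell_r=\xi_r/C_r$. For non-extreme $r$, we have $1/C_r=1/\varphi_r+O(\bar r^{-4/3})$. The sum of $C_r^{-2}$ over these ranks is $O(V^{-1/8})$, so Bernstein's inequality gives the first claim.

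The lowest non-extreme vertex therefore has label $-\frac7{24}\log g+O(1)$. Since $C_r\ge\max(1,3r-2\log\log g)$ for $r<V^{1/8}$,
$$\mathbb E\exp\Big(\frac12\sum_{r<V^{1/8}}\frac{\xi_r}{C_r}\Big)=\prod_{r<V^{1/8}}\Big(1-\frac1{2C_r}\Big)^{-1}\le g^{1/48+o(1)}.$$
Hence $\ell_1\le-\frac13\log g-t$ has probability at most $g^{o(1)}e^{-t/2}$, up to a negligible term. The same holds at the top. The bound on areas then follows from (2.3). ∎

By (3.1), the first claim of the lemma implies
$$\sum_{r\text{ non-extreme}}e^{5|\ell_r|/2}\le Kg .\tag{3.4}$$

Now condition also on labels of the scheme satisfying the first two claims. Discard the $O(g^{1/8})$ edges with an extreme endpoint. Let $\rho_i$ be the mean occupation density of the remaining paths, each counted once for each of its sides lying in face $i$. By (2.2), one side of an edge $e$ contributes the function $f_e=e^{-2\operatorname{dist}(\cdot,[\ell_e^-,\ell_e^+])}$. In the sense of distributions,
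$$4f_e-f_e''=4\cdot\mathbf 1_{[\ell_e^-,\ell_e^+]}+2\,\mathrm{Dirac}(\ell_e^-)+2\,\mathrm{Dirac}(\ell_e^+).$$

Sum this over the sides in face $i$. By Proposition 3.1, the indicator functions add up asymptotically to $2\pi_i\varphi$, and the endpoints to $6\pi_i\varphi$. So the right side is asymptotically $20\pi_i\varphi$. Since $(4-\partial^2)\operatorname{sech}^4(y/2)=5\operatorname{sech}^6(y/2)$, we get
$$\frac{\rho_i(y)}g\,dy-\frac{15}2\,\pi_i\operatorname{sech}^4(y/2)\,dy\longrightarrow0 .\tag{3.5}$$
By (3.4), this holds against continuous functions that are $O(e^{|y|})$, uniformly over equicontinuous families with such a bound.

**Proposition 3.3.** *W.o.p., uniformly in $y\ge-3L/4$,*
$$A_i(y)=(\pi_i+o(1))\,80g\,F(y).$$

*Proof.* The discarded limbs have total area $O(g^{1/8}\log^3g)$, whereas $gF(y)\ge cg^{1/4}$. The other limbs contribute a conditional mean
$$2\int\rho_i(x)h_y(x)\,dx,\qquad h_y(x)=\int_{-\infty}^ye^{-|x-z|}dz .$$
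The functions $h_y/F(y)$ are locally equicontinuous and bounded by $K(1+e^{-x})$. Moreover, the convolution of $e^{-|x|}$ with $\operatorname{sech}^4(x/2)$ is $\frac43\operatorname{sech}^2(x/2)=\frac{16}3F'(x)$. So (3.5) shows that the mean is $(\pi_i+o(1))80gF(y)$.

The limbs are independent, and by (2.3) their contributions can be truncated at $\log^3g$ with a negligible error. Bernstein's inequality gives the claim for each $y$. Monotonicity in $y$ makes it uniform. ∎

**Lemma 3.4.** *With probability $1-o(1)$, all labels of the core lie in $[-0.6L,0.6L]$. The variable $g^{-1}\int_{\mathrm{core}}e^{3|\ell|/2}dt$ is tight. For $i\ne j$, in probability,*
$$\frac1g\int_{\text{core sides in face }i}e^{\pm\ell}\,dt=40\pi_i+o(1),\qquad\frac1g\sum_{e\text{ between faces }i,j}e^{-2\ell_e^-}=120\pi_i\pi_j+o(1).$$

*Proof.* Suppose that $|\ell_r|\le0.4L$ for all $r$. The extreme vertices then contribute $O(g^{1/8+4/5})=o(g)$ to $\sum_re^{2|\ell_r|}$. By (3.4), this sum is $O(g)$, and the contribution of large $|\ell_r|$ is uniformly small. The first two claims follow from (2.2).

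Given the labels of the scheme, the times that the paths spend in a bounded interval are independent and have bounded second moments. The first limit thus follows from (3.5) and $\int e^{\pm y}\operatorname{sech}^4(y/2)\,dy=16/3$. The second follows from Proposition 3.1 and
$$2\int\frac{3\varphi(y)e^{-2y}}{1+e^y}\,dy=64\,\varphi(0)=30V.\qquad∎$$

### 3.3 Proof of Theorem 1.2

Take $k=1$. Propositions 2.3 and 3.3 show that, w.o.p.,
$$m(s_1)+\delta_1=o(1).\tag{3.6}$$
They also show that the estimate below holds for $x=s_1$ and $y\ge-0.74L$. The functions $m$ and $\log F$ are Lipschitz, so Lemma 2.4 extends it to all centers. Thus, w.o.p.,
$$\mu\big(B(x,m(x)+y)\big)=(1+o(1))\,80g\,F(y)\qquad\text{for all }x\in\mathsf S\text{ and }y\ge-0.7L.\tag{3.7}$$
This implies Theorem 1.2. It also implies that $m(x)\ge0.7L$ for all $x$. ∎

## 4. Distances between typical points

We measure the distance between two points against their medians by setting
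$$X(x,x')=d(x,x')-m(x)-m(x')+L .$$
We write $m_i=m(s_i)$ and $X_{ij}=X(s_i,s_j)$.

### 4.1 Delays and face proportions

**Lemma 4.1.** *The following holds outside an $\mathbf M_k$-negligible set. If $X_{ij}\ge-L/4$ for all $i\ne j$, or if all labels of the core are at least $-0.6L$, then*
$$e^{-\delta_i-m_i}=\pi_i+o(1)\qquad\text{for all }i.\tag{4.1}$$

*Proof.* We first show that the balls $\{d_i\le-2L/3\}$ are disjoint. For this, it suffices that $d(s_i,s_j)+\delta_i+\delta_j>-4L/3$. Under the second assumption, this follows from Proposition 2.3(3).

Under the first, note that $\mu\{d_i\le0\}\le\sum_jA_j(0)=(40+o(1))g$. By (3.7), this gives $\delta_i+m_i\ge-o(1)$. Hence
$$d(s_i,s_j)+\delta_i+\delta_j\ge X_{ij}-L-o(1)>-4L/3 .$$

As the balls are disjoint, Proposition 2.3(2) shows that the $i$-th one has area exactly $A_i(-2L/3)$. Comparing Proposition 3.3 with (3.7) gives (4.1). ∎

For every $\eta>0$, it follows that
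$$\mathbf M_k\big(\min_i\pi_i\ge\eta\big)\le K_\eta .\tag{4.2}$$
Indeed, this event depends only on the scheme. Given a regular ranked scheme, the core stays above $-0.6L$ with probability $1-o(1)$. Then (4.1) confines $(\delta_i+m_i)_i$ to a bounded set, and such a constraint has bounded $\mathbf M_k$-measure.

### 4.2 The limit law

**Proposition 4.2.** *Under $\mathbb P^{(k)}$, the family $\big((m_i-L)_i,(X_{ij})_{i<j}\big)$ converges in distribution to $\big((G_i)_i,(-G_{ij})_{i<j}\big)$.*

*Proof.* **Step 1: minima of labels.** Condition on a regular ranked scheme in which all $\pi_i$ are bounded away from $0$. Given the labels of the scheme, the $\beta_{ij}$ are independent, and (2.2) gives
$$\mathbb P(\beta_{ij}>-z)=\prod_{e\text{ between faces }i,j}\big(1-e^{-2(\ell_e^-+z)}\big),\qquad z=L/2+O(1).$$
Given the core, the $\delta_i$ are independent, and (2.1) gives
$$\mathbb P(\delta_i>-z)=\exp\Big(-2\int_{\text{core sides in face }i}u(\ell+z)\,dt\Big),\qquad z=L+O(1).$$
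By Lemma 3.4, the variables
$$E_i=120g\,\pi_i\,e^{\delta_i},\qquad E_{ij}=120g\,\pi_i\pi_j\,e^{2\beta_{ij}}$$
therefore converge to independent standard exponentials.

By (4.1), $m_i-L=-\log E_i+o(1)$ in probability. Similarly,
$$\widehat X_{ij}:=2\beta_{ij}-\delta_i-\delta_j-m_i-m_j+L=\log E_{ij}+o(1).$$
Proposition 2.3(3) says that $X_{ij}\le\widehat X_{ij}$, with equality when $k=2$. For $k=1$, the proof is complete.

**Step 2: removing the delays.** By the case $k=1$ and (3.7), the variables $m_i-L$ and $X_{ij}$ are tight under $\mathbb P^{(k)}$. Consider the events
$$W=\Big\{\max_{i,j}|\delta_i+m_i-\delta_j-m_j|\le1\Big\},\qquad W'=\Big\{\max_{i,j}|\log(\pi_i/\pi_j)|\le1\Big\}.$$
With probability $1-o(1)$, all delays in $W$ are admissible, and they form a set of fixed volume. So, under $\mathbf M_k(\,\cdot\mid W)$, the pointed surface is within $o(1)$ of $\mathbb P^{(k)}$ in total variation.

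The part of $W$ where (4.1) fails has measure $o(1)$, by the tightness of $X_{ij}$. The same is true of $W'$, by (4.2) and Lemma 3.4. Where (4.1) holds, $W$ and $W'$ can only differ if $(\delta_i+m_i)_i$ is within $o(1)$ of the boundary of the set defining $W$. Hence $\mathbf M_k(W\triangle W')\to0$.

We may thus compute the law of the pointed surface under $\mathbb P_{g,k}(\,\cdot\mid W')$. Since $W'$ depends only on the scheme, Step 1 applies.

This settles $k=2$. For general $k$, the case $k=2$ shows that $X_{ij}$ and $\widehat X_{ij}$ have the same limit law. Since $X_{ij}\le\widehat X_{ij}$, their difference tends to $0$ in probability. ∎

**Corollary 4.3.** *Under $\mathbb P_{g,1}$, let $x_1,\dots,x_n$ be further independent uniform points. Given the labeled map, the conditional law of $\big((\ell(x_i))_i,(d(x_i,x_j)-L)_{i<j}\big)$ converges in probability to the law of*
$$\big((G_i-G_{0i})_i,\ (G_i+G_j-G_{ij})_{i<j}\big),$$
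*where all the Gumbel variables are independent.*

*Proof.* By (3.6), $\ell(x_i)=X(s_1,x_i)+m(x_i)-L+o(1)$. Apply Proposition 4.2 to $s_1$ and two groups of $n$ points. The limits for the two groups are independent, so conditional expectations of bounded continuous functions have vanishing variance. ∎

### 4.3 An upper tail estimate

**Proposition 4.4.** *Uniformly in $t\ge0$, we have $\mathbb P^{(2)}(X_{12}\ge t)\le K\exp(-ce^t)$, up to a negligible term. Consequently, w.o.p.,*
$$\sup_{x,x'\in\mathsf S}X(x,x')\le2\log\log g.\tag{4.3}$$

*Proof.* Suppose that $X_{12}\ge t$ and that (3.7) holds. Then $d(s_1,s_2)\ge|m_1-m_2|+0.4L$, so all delays in $W$ are admissible. For these delays, (4.1) gives $\pi_1,\pi_2\ge1/4$ and $\delta_i+m_i\ge-o(1)$. Hence
$$2\beta_{12}=d(s_1,s_2)+\delta_1+\delta_2\ge t-L-1 .$$
It is therefore enough to bound $\mathbf M_2(\pi_1,\pi_2\ge1/4,\ 2\beta_{12}\ge t-L-1)$.

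By Proposition 3.1 and Lemma 3.2, there are then w.o.p. at least $cg$ edges between the two faces with $\ell_e^-\le0$. By (2.2), each of their paths independently goes below $(t-L-1)/2$ with probability at least $c\min(1,e^{t-L})$. Together with (4.2), this gives the first claim. Since $X$ is Lipschitz, Lemma 2.4 gives (4.3). ∎

## 5. Extremal points

We now work under $\mathbb P_{g,1}$. The source $s_1$ is only an auxiliary point. The points $x_i$ of Theorem 1.1 are sampled independently of it. A *tree* is one of the trees grafted on the core. For $v\in\mathbb R$, we set
$$\mathcal D_v=\{w\in\mathsf S:\ell(w)\ge L-v\}.$$

By Lemma 3.4, given the core, the number of trees reaching level $L-v$ is Poisson with parameter
$$4\int_{\mathrm{core}}u(L-v-\ell)\,dt=e^v+o(1)\tag{5.1}$$
in probability, for fixed $v$. The labels of the roots of these trees are tight.

### 5.1 Cutting at a neck

Let $q$ be a point of a tree that is neither a leaf nor a branch point, and let $\tau_q$ be the subtree of its descendants. We call $q$ an *$\varepsilon$-neck* if all labels in $\tau_q$ are at least $\ell(q)-\varepsilon$. Removing $\tau_q$ leaves a labeled map with a marked leaf $q$. We write $d^\flat$ for the metric of the surface that it encodes.

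The lower bounds in the next lemma are variants of the cactus bound [CLGM13].

**Lemma 5.1.** *Let $q$ be an $\varepsilon$-neck, and assume that some label outside $\tau_q$ is less than $\ell(q)-\varepsilon$. Let $z,z'\notin\tau_q$, and let $w\in\tau_q$ satisfy $\ell(w)\ge\ell(q)$. Then*
$$0\le d(z,z')-d^\flat(z,z')\le2\varepsilon,\qquad0\le d(w,z)-d^\flat(q,z)-\big(\ell(w)-\ell(q)\big)\le4\varepsilon .$$

*Proof.* Let $I$ be the arc of the contour coding $\tau_q$. For $0\le h\le\varepsilon$, let $\gamma(h)$ be the first point after $q$ in the pruned contour with label $\ell(q)-h$. Define $f(t)=d^\flat(z,t)$ for $t\notin I$, and
$$f(t)=d^\flat\big(z,\gamma((\ell(q)-\ell(t))_+)\big)+(\ell(t)-\ell(q))_+\qquad\text{for }t\in I .$$
The function $f$ takes equal values at times coding the same point.

It is also $1$-Lipschitz for $d^\circ$. This is clear for two times in $I$, and for two times outside $I$. Suppose that $t\in I$ and $t'\notin I$ are joined by an arc with minimal label $y$, and put $h=(\ell(q)-\ell(t))_+$. In the pruned contour, $\gamma(h)$ and $t'$ are joined by an arc with labels at least $y$. This gives $|f(t)-f(t')|\le\ell(t)+\ell(t')-2y$. Hence $f\le d(z,\cdot)$, which proves both lower bounds.

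For the upper bounds, take a chain from $z$ to $z'$ that nearly realizes $d^\flat(z,z')$. A link $(t,t')$ becomes longer when $\tau_q$ is restored only if its optimal arc contains $q$ and has minimal label $y\ge\ell(q)-\varepsilon$. In that case, $d(t,q)\le\ell(t)+\ell(q)-2y$, and similarly for $t'$.

Reroute the chain through $q$, from the start of the first such link to the end of the last one. This costs at most $2\varepsilon$. The last inequality follows, since $d(w,q)\le\ell(w)-\ell(q)+2\varepsilon$. ∎

We will apply this lemma successively to necks in distinct trees. We also need the effect of cutting on the law of the map. Mark points $q_1,\dots,q_p$ in distinct trees according to the length measure, and remove the subtrees $\tau_{q_a}$. By the Mecke formula and the spinal decomposition, the pruned map $M^\flat$, the marked points and the subtrees are distributed according to
$$\mathbb P_{g,1}(dM^\flat)\prod_{a=1}^p\mu(dq_a)\,\mathbf n_{\ell(q_a)}(d\tau_a),\tag{5.2}$$
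restricted to points $q_a$ in distinct trees. In other words, the cut points are typical points of the pruned surface.

### 5.2 Necks of tall trees

Consider a tree with law $\mathbf n_x(\,\cdot\mid\max\ell\ge H)$. For an interval $J$, let $\mathcal N(J)$ be the set of $\varepsilon$-necks $q$ such that $\ell(q)\in J$ and $\tau_q$ reaches level $H$. We write $|\mathcal N(J)|$ for its length.

**Lemma 5.2.** *For each $\varepsilon\in(0,1]$, there is $\varrho>0$ such that the root is an $\varepsilon$-neck with probability tending to $\varrho$ as $H-x\to\infty$. Here we mean that all labels are at least $x-\varepsilon$. Moreover, the following hold uniformly for $|x|\le T/2$ and $1\le T\le H/100$.*

1. *With probability $1-O(e^{-cH})$, all points with label at least $H$ descend from every point of $\mathcal N([-2T,2T])$.*
2. *We have $|\mathcal N([T,2T])|/T\to\varrho$ in probability, as $H\to\infty$ and then $T\to\infty$.*
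3. *For $\varepsilon=1$, we have $|\mathcal N([-2T,2T])|\ge1$ with probability $1-O(e^{-c\sqrt T})$.*

*Proof.* Let $R=H-x$. Apply the spinal decomposition at height $t=R/4$, marking a subtree that reaches $H$. We compare the result with the following object: a Brownian motion $B$ with drift $1$, started from $x$ and run for time $t$, with two forests and a final tree of law $\mathbf n_{B_t}(\,\cdot\mid\max\ell\ge H)$.

Restrict to the event that $B$ stays below $x+R/2$ and that neither forest reaches $H$. For the comparison object, this event has probability $1-O(e^{-cR})$. On it, the marked subtree is the only possible one, and Girsanov's formula gives the density
$$e^{-(B_t-x)}u(H-B_t)=u(R)\big(1+O(e^{-R/2})\big).$$
So our tree can be coupled with the comparison object with probability $1-O(e^{-cR})$.

With the same probability, $B_t\ge x+R/8$, and the final tree stays above $x+R/16$, by Lemma 2.1. This proves the first claim.

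Now replace the final tree by the continuation of $B$ and of its forests up to time $\infty$. This continuation also stays above $x+R/16$ with probability $1-O(e^{-cR})$. We may therefore study the necks along the spine of this infinite tree.

The indicator that time $s$ is an $\varepsilon$-neck depends only on the increments after time $s$. It is thus a stationary and ergodic process. Its mean $\varrho$ is positive: with positive probability, $B_s\ge x-\varepsilon/2+s/2$ for all $s$, and in that case the number of trees going below $x-\varepsilon$ is Poisson with finite mean. The statement about the root and the second claim follow from this and the ergodic theorem.

For the third claim, we may assume that $T$ is large. Split $[0,T/2]$ into intervals of length about $\sqrt T$. For such an interval $[s,s']$, consider the event that all times in $[s,s+1]$ are $1$-necks when the tree is truncated at time $s'$. These events are independent and have probability at least $c$. The truncation changes each of them with probability $O(e^{-c\sqrt T})$. Finally, $B$ stays in $[-2T,2T]$ up to time $T/2$ with probability $1-O(e^{-cT})$. ∎

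### 5.3 The highest trees

Let $G'_{0a}$, $a\ge1$, be further independent Gumbel variables, and set
$$I_v=\{a:Y_a-G'_{0a}\ge-v\}.$$
This set is finite, and it increases to the set of all indices as $v\to\infty$. We use the convention $\max\varnothing=-\infty$.

**Proposition 5.3.** *Fix $v$. Jointly with $d(x_i,x_j)-L\to G_i+G_j-G_{ij}$, we have, in distribution in $[-\infty,\infty)$,*
$$\sup_{w\in\mathcal D_v}d(x_i,w)-2L\longrightarrow G_i+\max_{a\in I_v}(Y_a-G'_{ia}),$$
$$\operatorname{diam}(\mathcal D_v)-3L\longrightarrow\max_{\substack{a<b\\a,b\in I_v}}(Y_a+Y_b-G''_{ab}).$$

*Proof.* Let $H=L-v$. We may restrict to cores satisfying the conclusions of Lemma 3.4. Fix $p$, and consider the event that exactly $p$ trees reach $H$. List them in random order, and let $L+z_a$ be the largest label of the $a$-th one.

Fix $\varepsilon$ and $T$. In the $a$-th tree, choose $q_a\in\mathcal N([T,2T])$ according to the normalized length measure. We let $g\to\infty$, then $T\to\infty$, then $\varepsilon\to0$.

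**Step 1: the law of the pruned map.** By (2.1) and Lemma 5.2, for fixed $y$ and $z\ge-v$,
$$\mathbf n_y(\min\ell\ge y-\varepsilon,\ \max\ell\ge L+z)=(\varrho+o(1))\,\tfrac32e^{y-L-z}=(\varrho+o(1))\,\frac{e^{y-z}}{80g}.\tag{5.3}$$
By the spinal decomposition, the mean of $|\mathcal N([T,2T])|/(\varrho T)$ is therefore at most $1+o(1)$. By Lemma 5.2, this ratio then tends to $1$ in $L^1$.

Given the core and $p$, the trees are independent. We may thus replace each normalized length measure by the length measure divided by $\varrho T$, at the cost of a vanishing error in total variation.

Now apply (5.2) and (5.3). On the event under consideration, the law of $(M^\flat,(q_a),(z_a))$ is asymptotically
$$\frac1{p!}\,\mathbb P_{g,1}(dM^\flat)\,\mathbf 1\{\text{no tree reaches }H\}\prod_{a=1}^p\Big[\frac{\mu(dq_a)}{80g}\ \frac{e^{\ell(q_a)}\mathbf 1_{[T,2T]}(\ell(q_a))}T\ e^{-z_a}\mathbf 1_{z_a\ge-v}\,dz_a\Big].\tag{5.4}$$
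This holds against bounded test functions that are Lipschitz in the $z_a$. The restriction to distinct trees can be dropped, since each tree has area at most $\log^3g$. For the same reason, the $x_i$ may be taken uniform in the pruned surface.

**Step 2: distances.** By (5.1), the indicator in (5.4) has mean $\exp(-e^v)+o(1)$. It is a function of $M^\flat$, so Corollary 4.3 applies to the points $x_i$ and $q_a$ regardless of its value.

Let $\widetilde G_a$ be the variable that plays the role of $G_i$ for the point $q_a$. We may then replace
$$\ell(q_a),\qquad d^\flat(x_i,q_a)-L,\qquad d^\flat(q_a,q_b)-L$$
respectively by
$$\widetilde G_a-G'_{0a},\qquad G_i+\widetilde G_a-G'_{ia},\qquad\widetilde G_a+\widetilde G_b-G''_{ab}.$$

All points of $\mathcal D_v$ lie above the necks, by Lemma 5.2. Two points above the same neck are at distance at most $2L+O(1)$, so such pairs do not contribute to the limit. For the other pairs, Lemma 5.1 shows that the largest distances are attained at the tops $w_a$ of the trees, up to $O(p\varepsilon)$.

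Set $Y_a=z_a+G'_{0a}$. Up to $O(p\varepsilon)$, we obtain
$$d(x_i,w_a)-2L=G_i+Y_a-G'_{ia},\qquad d(w_a,w_b)-3L=Y_a+Y_b-G''_{ab}.$$
The variables $\widetilde G_a$ have cancelled. Integrating them out of the weight in (5.4) gives
$$\frac1T\,\mathbb E\Big[e^{\widetilde G_a-G'_{0a}}\,\mathbf 1_{[T,2T]}(\widetilde G_a-G'_{0a})\ \Big|\ G'_{0a}\Big]\ \xrightarrow[T\to\infty]{}\ e^{-G'_{0a}},$$
and the left side is bounded by its limit.

Finally, $e^{-z}e^{-G'_{0a}}\,dz=e^{-y}\,dy$ for $y=z+G'_{0a}$. So (5.4) becomes the law of the marked Poisson points $(Y_a,G'_{0a})_{a\in I_v}$ on the event $|I_v|=p$. Summing over $p$ concludes. ∎

### 5.4 Tightness

It remains to show that lower trees do not matter. They are more numerous, but Proposition 4.4 prevents them from making up for their smaller height.

**Lemma 5.4.** *For every $\eta>0$, there is $b$ such that the following holds with probability at least $1-\eta$, for $g$ large. For all $v\ge0$ and all $w,w'\in\mathcal D_v$,*
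$$X(w,w')\le v/2+b,\qquad X(x_1,w)\le v/2+b.$$

*Proof.* By (4.3), it suffices to treat integers $v\le4\log\log g+1$. We restrict to cores that stay in $[-0.6L,0.6L]$ and satisfy $\int e^{3|\ell|/2}dt\le Kg$. For $K$ large, this excludes an event of probability at most $\eta/4$.

Take $\varepsilon=1$, $H=L-v$ and $T=K_1(v+b)^2$, where $K_1$ is a large constant. The mean number of trees reaching $H$ is at most $Ke^v$. Those whose root label lies outside $[-T/2,T/2]$ have mean number at most $Ke^{v-T/4}$.

By Lemma 5.2, outside an event of probability $Ke^{-v-b}+g^{-c}$, every tree reaching $H$ has two properties. Its set $\mathcal N([-2T,2T])$ has length at least $1$, and all its points in $\mathcal D_v$ lie above all these necks. We also assume (3.7), that all trees have area at most $\log^3g$, and that $\delta_1<-L/2$. The last condition ensures that Lemma 5.1 applies.

Suppose that $w,w'\in\mathcal D_v$ lie in distinct trees, above such necks $q,q'$. Remove $\tau_q$ and $\tau_{q'}$, and let $m^\flat$ and $X^\flat$ refer to the pruned surface. By Lemma 5.1, at least $40\%$ of the area of $\mathsf S$ is at distance at least $m^\flat(q)+\ell(w)-\ell(q)-K$ from $w$. By (3.7), this gives
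$$m(w)\ge m^\flat(q)+\ell(w)-\ell(q)-K.$$
The same holds for $w'$. Using Lemma 5.1 again, we find
$$X(w,w')\le X^\flat(q,q')+K .$$

Thus, if $X(w,w')>v/2+b$, the pairs of necks with $X^\flat(q,q')\ge v/2+b-K$ have measure at least $1$. By (5.2) and Proposition 4.4, the mean measure of such pairs is at most
$$Kg^2\,u(H-2T)^2\ \mathbb P^{(2)}(X_{12}\ge v/2+b-K)\le K\exp\big(2v+4T-c\,e^{v/2+b}\big),$$
up to a negligible term. The sum of these bounds over $v$ tends to $0$ as $b\to\infty$.

The pairs $(x_1,w)$ are treated in the same way, with a single neck. Finally, suppose that $w$ and $w'$ lie above the same neck $q$. Then $d(w,w')\le\ell(w)+\ell(w')-2\ell(q)+2$. The argument above also gives $m(w)\ge m(q)+\ell(w)-\ell(q)-K$, and likewise for $w'$. Hence $X(w,w')\le L-2m(q)+K\le0$, since $m(q)\ge0.7L$. ∎

### 5.5 Proof of Theorem 1.1

We write $O_{\mathbb P}(1)$ for a tight term. Let $w$ be any point chosen in terms of $\mathsf S$ and the $x_i$ only, so that $s_1$ is uniform given $w$. By (3.7),
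$$d(s_1,w)=m(w)+O_{\mathbb P}(1).$$
Since $m(s_1)=L+O_{\mathbb P}(1)$, equation (3.6) gives
$$\ell(w)=m(w)-L+O_{\mathbb P}(1).\tag{5.5}$$
By (5.1), $\max\ell\le L+O_{\mathbb P}(1)$. Taking for $w$ a maximizer of $m$ yields
$$\max_xm(x)\le2L+O_{\mathbb P}(1).\tag{5.6}$$

Now let $(w,w')$ realize the diameter, and set $U=2L-\min(m(w),m(w'))$. Proposition 5.3 shows that $d(w,w')\ge3L-O_{\mathbb P}(1)$. With (5.6), this gives
$$X(w,w')\ge U-O_{\mathbb P}(1).$$
By (5.5), both points have label at least $L-U-O_{\mathbb P}(1)$. Lemma 5.4 then gives
$$X(w,w')\le\tfrac12\max(U,0)+O_{\mathbb P}(1).$$
Hence $U\le O_{\mathbb P}(1)$. By (5.5) again, for $v$ large enough, both points lie in $\mathcal D_v$ with probability arbitrarily close to $1$, for all large $g$.

Next, let $w$ be a farthest point from $x_i$, and set $U=2L-m(w)$. Proposition 5.3 gives $d(x_i,w)\ge2L-O_{\mathbb P}(1)$, and $m(x_i)=L+O_{\mathbb P}(1)$. So $X(x_i,w)\ge U-O_{\mathbb P}(1)$, and the same argument applies.

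We have shown that
$$\lim_{v\to\infty}\ \limsup_{g\to\infty}\ \mathbb P\Big(\operatorname{diam}(\mathsf S)\ne\operatorname{diam}(\mathcal D_v)\ \text{ or }\ \operatorname{ecc}(x_i)\ne\sup_{w\in\mathcal D_v}d(x_i,w)\Big)=0 .$$
As $v\to\infty$, the limits in Proposition 5.3 increase to those of Theorem 1.1. This proves the theorem for $\mathsf S$.

Finally, $\mathsf S$ is $\mathsf S_g$ with distances multiplied by $\lambda_g(1+O_{\mathbb P}(g^{-1/2}))$, and its diameter is of order $\log g$. Replacing this factor by $\lambda_g$ therefore changes all distances by $o(1)$ in probability. ∎

## References

[AB10] D. Aldous and S. Bhamidi. Edge flows in the complete random-lengths network. *Random Structures Algorithms* 37, 2010.

[BCL23] T. Budzinski, G. Chapuy and B. Louf. Distances and isoperimetric inequalities in random triangulations of high genus. arXiv:2311.04005, 2023.

[BH17] S. Bhamidi and R. van der Hofstad. Diameter of the stochastic mean-field model of distance. *Combin. Probab. Comput.* 26, 2017.

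[BL21] T. Budzinski and B. Louf. Local limits of uniform triangulations in high genus. *Invent. Math.* 223, 2021.

[BM22] J. Bettinelli and G. Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511, 2022.

[BW73] C. M. Bender and T. T. Wu. Anharmonic oscillator II. A study of perturbation theory in large order. *Phys. Rev. D* 7, 1973.

[Cha10] G. Chapuy. The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees. *Probab. Theory Related Fields* 147, 2010.

[CLGM13] N. Curien, J.-F. Le Gall and G. Miermont. The Brownian cactus I. Scaling limits of discrete cactuses. *Ann. Inst. Henri Poincaré Probab. Stat.* 49, 2013.

[CMS09] G. Chapuy, M. Marcus and G. Schaeffer. A bijection for rooted maps on orientable surfaces. *SIAM J. Discrete Math.* 23, 2009.

[Del03] J.-F. Delmas. Computation of moments for the length of the one dimensional ISE support. *Electron. J. Probab.* 8, 2003.

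[Gui10] E. Guitter. Distance statistics in large toroidal maps. arXiv:1003.0372, 2010.

[Jan99] S. Janson. One, two and three times $\log n/n$ for paths in a complete graph with random weights. *Combin. Probab. Comput.* 8, 1999.

[LG99] J.-F. Le Gall. *Spatial branching processes, random snakes and partial differential equations.* Birkhäuser, 1999.

[LG13] J.-F. Le Gall. Uniqueness and universality of the Brownian map. *Ann. Probab.* 41, 2013.

[Lio26] T. Lions. Typical distances in high-genus triangulations. arXiv:2606.27357, 2026.

[Lip77] L. N. Lipatov. Divergence of the perturbation-theory series and the quasi-classical theory. *Soviet Phys. JETP* 45, 1977.

[Mie09] G. Miermont. Tessellations of random maps of arbitrary genus. *Ann. Sci. Éc. Norm. Supér.* 42, 2009.

[Mie13] G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* 210, 2013.

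[Mir13] M. Mirzakhani. Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus. *J. Differential Geom.* 94, 2013.

[RW10] O. Riordan and N. Wormald. The diameter of sparse random graphs. *Combin. Probab. Comput.* 19, 2010.
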